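\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Id}{Id}
\newcommand{\dGP}{d_{\mathrm{GP}}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\begin{document}
\title{Sharp stability of the volume entropy inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g_0)$ be a closed oriented negatively curved locally symmetric manifold of dimension $n\geq 3$, for example a hyperbolic manifold. We prove that if a metric $g$ on $M$ has the volume of $g_0$, then the Gromov--Prokhorov distance from $(M,g)$ to $(M,g_0)$ is at most $C(h(g)-h(g_0))^{2/(n+3)}$, where $h$ is the volume entropy. The exponent is optimal for every such $M$. No curvature bound is assumed and no subset is removed. In particular, entropy minimizing sequences converge in the Gromov--Prokhorov topology, which answers a question of A.~Song. His stability theorem follows, with an explicit rate.
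\end{abstract}

\maketitle

\section*{Introduction}

Let $(M,g_0)$ be a closed, connected, oriented, negatively curved locally symmetric manifold of dimension $n\geq 3$. The volume entropy $h(g)$ of a Riemannian metric $g$ is the exponential growth rate of the volume of balls in the universal cover. Besson, Courtois and Gallot \cite{BCG95} proved that $g_0$ minimizes $h$ among metrics on $M$ of the same volume, and that it is the only minimizer up to isometry.

Song \cite[Theorem 0.1]{Song} showed that this minimum is stable after an excision. If $\Vol(M,g_i)=\Vol(M,g_0)$ and $h(g_i)\to h(g_0)$, then there are subsets $Z_i$, whose volumes and boundary areas tend to $0$, such that $M\setminus Z_i$ with its own path metric converges to $(M,g_0)$ in the measured Gromov--Hausdorff topology. That statement gives no rate, and it does not control the distance function of $(M,g_i)$, since paths through $Z_i$ might be shortcuts. Song asked whether $(M,g_i)$ itself converges to $(M,g_0)$ in the Gromov--Prokhorov topology. We show that it does, and we find the exact order of convergence.

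\begin{theo}\label{main}
There are constants $C,c,\delta_0>0$, depending only on $(M,g_0)$, such that the following holds.
\begin{enumerate}
\item Every Riemannian metric $g$ on $M$ with $\Vol(M,g)=\Vol(M,g_0)$ satisfies
$$\dGP\big((M,g),(M,g_0)\big)\leq C\,\big(h(g)-h(g_0)\big)^{\frac{2}{n+3}}.$$
\item For every $\delta\in(0,\delta_0]$ there is a metric $g$ conformal to $g_0$, of the same volume, with
$$h(g)\leq h(g_0)+\delta\quad\text{and}\quad \dGP\big((M,g),(M,g_0)\big)\geq c\,\delta^{\frac{2}{n+3}}.$$
\end{enumerate}
\end{theo}

Here each manifold carries its geodesic distance and its volume measure normalized to mass $1$. The distance $\dGP$ is the infimum, over isometric embeddings of the two spaces in a common metric space, of the Prokhorov distance between the two measures \cite[Chapter 27]{Villani}. It cannot be replaced by the Gromov--Hausdorff distance, because long thin hairs barely change the volume and the entropy.

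Part (1) comes from a more precise statement, in which the topology may vary.

\begin{theo}\label{precise}
There are $C,\delta_0>0$, depending only on $(M,g_0)$, with the following property. Let $(N,g)$ be a closed connected oriented Riemannian $n$-manifold with a map $f:N\to M$ of degree one. Suppose that $\Vol(N,g)=\Vol(M,g_0)$ and $h(g)\leq h(g_0)+\delta$, where $0<\delta\leq\delta_0$. Then $f$ is homotopic to a Lipschitz map $F$ such that:
\begin{enumerate}
\item $|\Vol(F^{-1}(E),g)-\Vol(E,g_0)|\leq C\delta$ for every Borel set $E\subset M$;
\item for every $\eps\in[\delta^{2/(n+3)},1]$ there is a compact set $S\subset N$ with
$$\Vol(N\setminus S,g)\leq C\delta\,\eps^{-\frac{n+1}{2}},\qquad \sup_{y,y'\in S}\big|\dist_g(y,y')-\dist_{g_0}(F(y),F(y'))\big|\leq C\eps.$$
\end{enumerate}
\end{theo}

In (2), $\dist_g$ is computed with all paths in $N$, including those which leave $S$. A short argument then gives a quantitative form of Song's theorem.

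\begin{coro}\label{excision}
There are $C,r_*>0$, depending only on $(M,g_0)$, such that in the setting of Theorem \ref{precise}, for every $r\in[\delta^{1/(2n+1)},r_*]$, there is an open set $Z\subset N$ with smooth boundary satisfying
$$\Vol(Z,g)\leq C\delta r^{-n-1},\qquad \Area(\partial Z,g)\leq C\delta r^{-n-2},$$
and such that $N\setminus Z$, with its path metric, is within $Cr$ of $(M,g_0)$ for both the Gromov--Hausdorff and the Gromov--Prokhorov distances.
\end{coro}

For $r=\delta^{1/(2n+1)}$, the volume is $O(r^n)$ and the area is $O(r^{n-1})$. We do not claim that the exponents in this corollary are optimal.

\subsection*{Historical comments}
The stability problem goes back to Courtois; see \cite{Song} for its history. It was studied under a lower Ricci bound in \cite{BBCG}, and near negatively curved metrics in \cite{GKL}. The closest work is \cite{Song}, which is written for hyperbolic manifolds and points out the extension to the other rank one spaces. It uses compactness for integral current spaces and equidistribution of geodesic spheres. Neither is used here.

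The assumptions on $M$ are natural. In dimension $2$ the minimizer is not unique. For products of hyperbolic manifolds, Jang \cite{Jang} found minimizing sequences which violate the conclusion of Song's theorem, and proved a weaker form of stability without control of $\Area(\partial Z_i)$.

\subsection*{Main ingredients}
The first ingredient is the barycenter map of \cite{BCG95}, with the quantitative Jacobian bound proved there and completed by Ruan \cite{Ruan} in the Cayley case. As in \cite{BCG95,Song}, we use that this map is uniformly Lipschitz near the points where that bound is almost attained.

The second is an average over thin pencils of curves, in the spirit of the segment inequality \cite{CC} and of the curve lifting argument of \cite{Song}. Its errors are controlled by a maximal function of Nikodym type, which we estimate by C\'ordoba's $L^2$ method \cite{Cordoba}; see \cite{MS} for such maximal functions on manifolds. The third is a variant of Sullivan's shadow lemma \cite{Sullivan}.

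The examples shorten $g_0$ in a very thin tube, like the drawstring metrics of Kazaras, Song and Xu \cite{KSX}. There the entropy is bounded from below, while we need a sharp bound from above.

\subsection*{Outline of the proofs}
The exponent has a simple meaning. To be visible to $\dGP$ at scale $\eps$, a shortcut must save a length $\eps$ for a set of starting points of volume $\eps$. From each such point, it is useful to a cone of directions of angle $\sqrt\eps$. The expected increase in entropy is therefore $\eps\cdot\eps\cdot\eps^{(n-1)/2}=\eps^{(n+3)/2}$.

The barycenter map $F$ is built from the distance functions $b_\gamma$ to the points of an orbit in a cover of $N$. When the entropy is almost minimal, their gradients agree with gradients of Busemann functions up to an error of mean square $O(\delta)$. We integrate along pencils of width $r=\sqrt\eps$. This bounds distances from above, and it shows that some $b_\gamma$ decreases at almost unit speed along the pencil. Since $b_\gamma$ is $1$-Lipschitz on the whole cover, this excludes all shortcuts, wherever they pass. A separate argument treats shortcuts in distant homotopy classes.

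\subsection*{Organisation}
Section \ref{s1} concerns the barycenter map, and Section \ref{s2} the pencils and the maximal function. Theorem \ref{precise}, Theorem \ref{main} (1) and Corollary \ref{excision} are proved in Section \ref{s3}. Section \ref{s4} contains the examples.

\section{The barycenter map and its inverse}\label{s1}

\subsection{Notation and standard facts}
Write $M=X/\Gamma$, with the curvature of $X$ scaled to have maximum $-1$. Let $d$ be the distance of $X$, $D$ the diameter of $M$, and $h_0=h(g_0)$. Sets, functions and measures on $M$ are identified with their $\Gamma$-invariant lifts. Constants $C,c>0$ depend only on $(M,g_0)$, and on a radius $R$ when one has been fixed. We write $C_R$ to stress the latter dependence.

For $\theta\in\partial X$, let $B_\theta$ be the Busemann function vanishing at a base point $o$, and let $\xi_\theta=\nabla B_\theta$. The unit vector $-\xi_\theta$ points to $\theta$. For a unit vector $v\in T_xX$, define the cap
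$$\cC(v,r)=\{\theta\in\partial X;\ \angle(v,-\xi_\theta(x))\leq r\}.$$
Let $\nu_x$ be the visual probability measure at $x$. We use the following facts.

(A) We have $\nabla^2B_\theta=\frac13\mathcal R_{\xi}+\frac23(\Id-\xi\otimes\xi)$, where $\xi=\xi_\theta$ and $\mathcal R_\xi$ is the Jacobi operator, whose eigenvalues are $0$, $1$ and possibly $4$. So this Hessian is a linear function of $\xi\otimes\xi$. It has trace $h_0$ and lies between $\Id-\xi\otimes\xi$ and twice that form.

(B) We have $\frac{d\nu_x}{d\nu_{x'}}(\theta)=e^{-h_0(B_\theta(x)-B_\theta(x'))}$.

(C) Jacobi fields give two estimates at bounded scales. First, suppose that two unit vectors are at distance at most $b$ in $T^1X$ and their base points at distance at most $a$. At time $|t|\leq R$, the corresponding geodesics are at distance at most $C_R(a+|t|b)$, and their tangent vectors at distance at most $C_Rb$. Second, suppose that two points of a geodesic line $\ell'$, at distance $t\geq a$ from each other, are within $a$ of a line $\ell$. If $t\leq s\leq 4R$, then the points of $\ell'$ within $s$ of them are within $C_R\,as/t$ of $\ell$.

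(D) Define the shadow $\Sh(x,z)=\{\theta;\ \angle_z(x,\theta)\geq\pi/2\}$. For $\theta\in\Sh(x,z)$, comparison with the hyperbolic plane shows that the ray $[x,\theta)$ passes within distance $1$ of $z$, and that $\angle_x(z,\theta)\leq Ce^{-d(x,z)}$.

Given $x\in X$ and a probability measure $\mu$ on $\partial X$, set
$$H=\int\xi_\theta(x)\otimes\xi_\theta(x)\,d\mu,\qquad K=\int\nabla^2B_\theta(x)\,d\mu.$$
By (A), $K$ is a linear function of $H$, it has trace $h_0$, it satisfies $K\geq\Id-H$, and it equals $\frac{h_0}{n}\Id$ when $H=\frac1n\Id$. Norms of matrices are Hilbert--Schmidt norms.

\begin{theo}[{\cite[Proposition B.5]{BCG95}; \cite{Ruan} in the Cayley case}]\label{det}
There is $a_0>0$, depending only on $X$, such that for every $\mu$ in the Lebesgue class,
$$\frac{(\det H)^{1/2}}{\det K}\leq\Big(\frac{\sqrt n}{h_0}\Big)^n\Big(1-a_0\big|H-\tfrac1n\Id\big|^2\Big).$$
\end{theo}

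\subsection{The defect in the Jacobian bound}
Let $(N,g)$ be as in Theorem \ref{precise}. Multiply all lengths in $N$ by $1+2\delta/h_0$. This changes volumes and bounded distances by $O(\delta)$, so it suffices to prove the theorem under the assumptions
\begin{equation}\label{normal}
h(g)<h_0,\qquad \Vol(N,g)\leq\Vol(M,g_0)+C\delta.
\end{equation}
The homomorphism $f_*$ is onto. Let $Y$ be the cover of $N$ associated with $\ker f_*$, with distance $d_Y$ and deck group $\Gamma$. Fix $y_0\in Y$ and set
$$b_\gamma(y)=d_Y(y,\gamma y_0),\qquad m(y)=\sum_{\gamma\in\Gamma}e^{-h_0b_\gamma(y)},\qquad \mu_y=\frac1{m(y)}\sum_{\gamma\in\Gamma}e^{-h_0b_\gamma(y)}\,\mathbf 1_{\gamma}\otimes\nu_{\gamma o},$$
where $\mathbf 1_\gamma$ is the unit mass at $\gamma$. The series converges by \eqref{normal}. Thus $\mu_y$ is a probability measure on $\Gamma\times\partial X$. For $A\subset\partial X$ we abbreviate $\mu_y(\Gamma\times A)$ to $\mu_y(A)$. The function $\log m$ is $\Gamma$-invariant and $h_0$-Lipschitz, and
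\begin{equation}\label{RN}
\frac{d\mu_{y'}}{d\mu_y}(\gamma,\theta)=\frac{m(y)}{m(y')}\,e^{h_0(b_\gamma(y)-b_\gamma(y'))}.
\end{equation}

Following \cite{BCG95}, let $F(y)$ be the minimum point of the proper, strictly convex function $x\mapsto\int B_\theta(x)\,d\mu_y$. It is characterized by
\begin{equation}\label{bar}
\int\xi_\theta(F(y))\,d\mu_y=0.
\end{equation}
The map $F:Y\to X$ is equivariant. It is locally Lipschitz by the implicit function theorem with a Lipschitz parameter. So it descends to a Lipschitz map $F:N\to M$ homotopic to $f$.

Let $H,K$ be the forms associated with $F(y)$ and $\mu_y$. At almost every $y$, the map $F$ and all the $b_\gamma$ are differentiable, and $\eta_\gamma:=\nabla b_\gamma$ has norm $1$. Differentiating \eqref{bar} at such a point gives
\begin{equation}\label{dF}
K\circ dF=h_0\,\Xi,\qquad\text{where }\ \Xi(v)=\int\langle\eta_\gamma,v\rangle\,\xi_\theta\,d\mu_y.
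\end{equation}
Let $J=\det dF$ be the signed Jacobian, and let $q=1-J$.

\begin{lemme}\label{defect}
Almost everywhere, $|J|\leq1$ and $|H-\frac1n\Id|^2\leq Cq$. There is $q_0\in(0,\frac12)$ such that at almost every $y$ with $q(y)\leq q_0$ we have $|H-\frac1n\Id|\leq\frac1{10n}$, and there is a linear isometry $O:T_yY\to T_{F(y)}X$ with
$$|dF^{-1}-O^{-1}|^2+\int|\xi_\theta-O\eta_\gamma|^2\,d\mu_y\leq Cq.$$
\end{lemme}

\begin{proof}
The form $H'=\int\eta_\gamma\otimes\eta_\gamma\,d\mu_y$ has trace $1$. By Cauchy--Schwarz, $(\det\Xi)^2\leq\det H\det H'\leq n^{-n}\det H$. Then \eqref{dF} and Theorem \ref{det} give $|J|\leq1-a_0|H-\frac1n\Id|^2$, which proves the first claims.

Suppose that $q$ is small. The matrix $\frac n{h_0}K-\Id$ is trace free and has norm at most $C\sqrt q$. So $\det(\frac n{h_0}K)\geq1-Cq$. Take the polar decomposition $n\Xi=O\Sigma$. Then
$$\det\Sigma=J\det(\tfrac n{h_0}K)\geq1-Cq,\qquad \tr\Sigma=n\int\langle\xi_\theta,O\eta_\gamma\rangle\,d\mu_y\leq n.$$
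Apply the inequality $\log s\leq s-1-c(s-1)^2$, valid on $(0,n]$, to the eigenvalues of $\Sigma$. We get
$$(n-\tr\Sigma)+c|\Sigma-\Id|^2\leq Cq.$$
The lemma follows, since $\int|\xi_\theta-O\eta_\gamma|^2d\mu_y=\frac2n(n-\tr\Sigma)$ and $dF=(\frac n{h_0}K)^{-1}O\Sigma$.
\end{proof}

Since $F$ has degree one, $\int_{F^{-1}(E)}J=\Vol(E)$ for every Borel set $E\subset M$. With \eqref{normal} this gives
\begin{equation}\label{TV}
\int_Nq\leq C\delta,\qquad 0\leq\Vol(F^{-1}(E))-\Vol(E)\leq C\delta.
\end{equation}
In particular, Theorem \ref{precise} (1) holds.

\subsection{Pushing forward Lipschitz functions}
The map $F:N\to M$ is onto, and the area formula gives $\int_M\#F^{-1}(x)\,dx\leq\Vol(N)$. So the points with several preimages form a set of volume at most $C\delta$. The image of $\{q>q_0\}$ also has volume at most $C\delta$. Hence there is a Borel set $G_0\subset M$, with $\Vol(M\setminus G_0)\leq C\delta$, such that each $x\in G_0$ has a single preimage $\psi x$, at which $q\leq q_0$ and \eqref{dF} and Lemma \ref{defect} hold. We also write $\psi$ for the equivariant lift, with values in $Y$. Set
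\begin{equation}\label{u}
u=\sqrt{q\circ\psi}\ \text{ on }G_0,\quad u=0\ \text{ elsewhere}.\qquad\text{Then }\ 0\leq u\leq1,\quad\int_Mu^2\leq C\delta.
\end{equation}
For $z\in G_0$ and any $x\neq z$, we have
\begin{equation}\label{hemi}
\mu_{\psi z}(\Sh(x,z))\geq\frac1{4n}.
\end{equation}
Indeed, let $e$ be the unit vector at $z$ pointing to $x$. The function $t=\langle\xi_\theta(z),e\rangle\in[-1,1]$ has mean zero by \eqref{bar}, and mean square at least $\frac1{2n}$. So $\mu_{\psi z}\{t\geq0\}\geq\int t_+=\frac12\int|t|\geq\frac1{4n}$.

For a Borel set $G\subset G_0$, define a measure on $M$ by
$$\sigma_G=\vol_{g_0}|_{M\setminus G}+F_\sharp\big(\vol_g|_{N\setminus\psi(G)}\big).$$
By \eqref{TV}, its mass is at most $2\Vol(M\setminus G)+C\delta$.

\begin{lemme}\label{push}
Let $\varphi:Y\to[-A,A]$ be $1$-Lipschitz, and let $G\subset G_0$ be Borel. There is $U\in L^1_{\mathrm{loc}}(X)$, equal to $\varphi\circ\psi$ on $G$, whose distributional derivative is $dU=\zeta+\rho$, where:
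\begin{itemize}
\item $\zeta$ is the bounded $1$-form equal to $d\varphi\circ dF^{-1}$ on $G$ and to $0$ elsewhere;
\item $\rho$ is a measure with $|\rho|\leq C(1+A)\sigma_G$.
\end{itemize}
\end{lemme}

\begin{proof}
On the open set $\{|H-\frac1n\Id|<\frac14\}$ we have $K\geq\frac13\Id$, so $|dF|\leq C$ by \eqref{dF}. By (A) and \eqref{RN}, the locally Lipschitz function $|H-\frac1n\Id|$ has gradient at most $C$ there. Composing it with a cutoff, we get a $C$-Lipschitz function $\chi:Y\to[0,1]$, equal to $1$ near $\psi(G_0)$, with $|dF|\leq C$ almost everywhere on its support. Set
$$U(x)=\sum_{y\in F^{-1}(x)}\sgn J(y)\,\chi(y)\varphi(y).$$
The map $F:Y\to X$ is proper. For a smooth compactly supported $(n-1)$-form $\varpi$ on $X$, the area formula and Stokes' theorem give
$$\int_XU\,d\varpi=\int_Y\chi\varphi\,F^*d\varpi=-\int_Yd(\chi\varphi)\wedge F^*\varpi.$$
The part of the last integral over $\psi(G)$ equals $\int_X\zeta\wedge\varpi$. Elsewhere the integrand is bounded by $C(1+A)|\varpi|\circ F$.
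\end{proof}

\section{Pencils of curves and a maximal inequality}\label{s2}

This section only involves $X$. Fix $R\geq1$ and let $0<r\leq1$.

\subsection{Thin pencils}
Define the width function
$$w(s)=\min\{s/2,\ rs^\alpha\},\qquad \alpha=\frac12+\frac1{2n}.$$
We need $\alpha>\frac12$ in Lemma \ref{pencil} and $\alpha(n-2)<\frac n2$ in Lemma \ref{nikodym}. The function $w$ is increasing and concave. On $(0,R]$ it satisfies $crs\leq w(s)\leq Cr$ and $w'(s)\leq\min\{\frac12,rs^{\alpha-1}\}$.

Let $\Lambda\geq 2$ be a constant depending on $R$, fixed in the next lemma. For a geodesic line $\ell$ through $x$, and $s=d(x,z)$, set
$$k_{x,\ell}(z)=\begin{cases}w(s)^{1-n}&\text{if }s\leq R\text{ and }\dist(z,\ell)\leq\Lambda w(s),\\0&\text{otherwise.}\end{cases}$$
The lower bound on $w$ and a sum over dyadic annuli give
\begin{equation}\label{kernel}
k_{x,\ell}(z)\leq Cr^{1-n}d(x,z)^{1-n},\qquad\int_{B(x,t)}k_{x,\ell}\leq Ct.
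\end{equation}

Let $x,x'\in X$ with $0<L=d(x,x')\leq R$. Let $\omega_0:[0,L]\to X$ be the geodesic from $x$ to $x'$, and $\ell$ the line containing it. Put $W(t)=w(\min\{t,L-t\})$. For $a$ in the unit ball of $T_xX$, with parallel transport $a(t)$ along $\omega_0$, the curve
$$\omega_a(t)=\exp_{\omega_0(t)}\big(W(t)a(t)\big)$$
joins $x$ to $x'$. Fix a smooth radial probability density $\beta$ supported in the unit ball, and set
$$\mathbb E[\,\cdot\,]=\int\beta(a)\int_0^L(\,\cdot\,)\,dt\,da,\qquad \kappa(z)=\int_0^LW(t)^{-n}\,\mathbf 1_{\{d(z,\omega_0(t))\leq W(t)\}}\,dt.$$
The exponential map does not decrease volumes, so $\mathbb E[\varphi(\omega_a)]\leq C\int\kappa\varphi$ for every Borel function $\varphi\geq0$. Let $\ell(z,\theta)$ be the line through $z$ with endpoint $\theta$.

\begin{lemme}\label{pencil}
If $\Lambda$ is large enough, the following holds for all $\theta\in\cC(\dot\omega_0(0),r)$.
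\begin{enumerate}
\item $|\dot\omega_a|\leq C$, $\ \int_0^L|\dot\omega_a+\xi_\theta|^2dt\leq Cr^2$, and $L\leq\length(\omega_a)\leq L+Cr^2$.
\item $\kappa(z)\leq C\big(k_{x,\ell}(z)+k_{x',\ell}(z)\big)$ and $\kappa(z)\leq C\big(k_{z,\ell(z,\theta)}(x)+k_{z,\ell(z,\theta)}(x')\big)$.
\item Let $U\in L^1_{\mathrm{loc}}(X)$ with $dU=\zeta+\rho$, where $\zeta$ is a bounded Borel $1$-form and $\rho$ is a measure. If $x,x'$ are Lebesgue points of $U$, then
$$\big|U(x')-U(x)-\mathbb E[\zeta(\dot\omega_a)]\big|\leq C\int\kappa\,d|\rho|.$$
\end{enumerate}
\end{lemme}

\begin{proof}
By (A) and (C), if $d(z,\omega_0(t))\leq W(t)$, then $-\xi_\theta(z)$ is within $Cr$ of $\dot\omega_0(t)$ in $T^1X$.

(1) The vector $\dot\omega_a(t)$ differs from the parallel transport of $\dot\omega_0(t)$ by at most $C(W+|W'|)$. So $|\dot\omega_a|\leq C$ and $|\dot\omega_a+\xi_\theta|\leq C(r+|W'|)$. Also $\int|W'|^2\leq Cr^2$, because $\alpha>\frac12$. Next, for any vector $v$ and any unit vector $e$,
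\begin{equation}\label{elem}
|v|+\langle v,e\rangle\leq\tfrac12|v+e|^2.
\end{equation}
Integrating this with $v=\dot\omega_a$ and $e=\xi_\theta$ gives $\length(\omega_a)\leq B_\theta(x)-B_\theta(x')+Cr^2\leq L+Cr^2$.

(2) Consider the times $t\leq L/2$ which contribute to $\kappa(z)$, and let $s=d(x,z)$. Then $t/2\leq s\leq3t/2$, so $\frac23w(s)\leq W(t)\leq2w(s)$. These times lie in an interval of length $4w(s)$, so they contribute at most $Cw(s)^{1-n}$. If there is such a time, then $\dist(z,\ell)\leq2w(s)$. Moreover, following $\ell(z,\theta)$ and $\ell$ backwards for time $t$, we get from (C) that
$$\dist(x,\ell(z,\theta))\leq C(W(t)+rt)\leq Cw(s).$$
The times $t\geq L/2$ are treated in the same way, with $x'$ in place of $x$.

(3) Let $\overline U(t)=\int\beta(a)U(\omega_a(t))\,da$ and $0<t_1<t_2<L$. The image of the vector measure $\beta(a)\dot\omega_a(t)\,da\,dt$, restricted to $t_1\leq t\leq t_2$, has a continuous compactly supported density $V$ with $|V|\leq C\kappa$. The identity $\overline U(t_2)-\overline U(t_1)=\int dU(V)$ holds for smooth $U$, and so for our $U$ by approximation. Since $W(t)=t/2$ for small $t$, we have $\overline U(t_1)\to U(x)$ as $t_1\to0$. Likewise $\overline U(t_2)\to U(x')$ as $t_2\to L$.
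\end{proof}

\subsection{A Nikodym type estimate}
For a Borel function $u:M\to[0,1]$, define
$$\mathcal Nu(x)=\sup_{\ell\ni x}\int_Xk_{x,\ell}\,u.$$

\begin{lemme}\label{nikodym}
There is $C_1=C_1(R)$ such that
$$\Vol\{x\in M;\ \mathcal Nu(x)>C_1r^2\}\leq Cr^{-2n-4}\Big(\int_Mu^2\Big)^2.$$
\end{lemme}

\begin{proof}
By \eqref{kernel}, the ball $B(x,r^2)$ contributes at most $(C_1-1)r^2$ to $\mathcal Nu(x)$, for a suitable $C_1$. Lift the set in the statement to a subset $E$ of a bounded fundamental domain, and write $|E|$ for its volume. For $x\in E$, choose measurably a line $\ell_x\ni x$ with $\int k_{x,\ell_x}u>C_1r^2$. This is possible because the integral is continuous in the line.

For each $s=2^{-j}R$ in $[r^2,R]$, set
$$T_s(x)=\{z\in \overline B(x,s);\ \dist(z,\ell_x)\leq\Lambda w(s)\},\qquad\Theta_s=w(s)^{1-n}\int_E\mathbf 1_{T_s(x)}\,dx.$$
Integrating over $E$ and using Cauchy--Schwarz, we find
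\begin{equation}\label{dual}
r^2|E|\leq C\|u\|_{L^2(M)}\sum_s\|\Theta_s\|_{L^2(X)}.
\end{equation}

Fix $s$ and write $w=w(s)$. Since $s\geq r^2$, we have $w\geq\frac12rs^\alpha$. Suppose that $T_s(x)$ meets $T_s(x')$, so that $d(x,x')\leq2s$, and let $\Delta=\dist(x',\ell_x)\leq2s$. We claim that
$$\Vol(T_s(x)\cap T_s(x'))\leq Cw^ns/\Delta.$$
Take two points of the intersection, at distance $t$. If $t\leq4\Lambda w$, then $t\Delta\leq Cws$. Otherwise, their projections to $\ell_{x'}$ are at least $t/2$ apart, within $s$ of $x'$, and within $2\Lambda w$ of $\ell_x$. Then (C) gives $t\Delta\leq Cws$ again. So the intersection has diameter at most $Cws/\Delta$. It lies in a tube of radius $\Lambda w$, and the claim follows.

For any $t>0$, separate the regions $\Delta>t$ and $\Delta\leq t$. As $n\geq3$, we obtain
$$\int_{E\cap B(x,2s)}\frac{dx'}{\Delta}\leq\frac{|E|}t+Cs\min\{t,2s\}^{n-2}\leq\frac{|E|}t+Cs^{n-2}t.$$
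The best choice of $t$ bounds this by $C|E|^{1/2}s^{n/2-1}$. Therefore
$$\|\Theta_s\|_{L^2}^2=w^{2-2n}\int_E\int_E\Vol(T_s(x)\cap T_s(x'))\leq C|E|^{3/2}w^{2-n}s^{n/2}\leq C|E|^{3/2}r^{2-n}s^{\frac12+\frac1n}.$$
The sum in \eqref{dual} is thus geometric, and $|E|^{1/4}\leq Cr^{-(n+2)/2}\|u\|_{L^2(M)}$.
\end{proof}

\section{The sharp stability theorem}\label{s3}

We return to the setting of Section \ref{s1}. Given $R\geq D+2$, we call $r$ \emph{admissible} if
$$\delta^{\frac1{n+3}}\leq r\leq r_R.$$
Here $r_R>0$ is a small constant depending only on $R$ and $(M,g_0)$, which may be decreased from one statement to the next.

\subsection{Upper bound for distances}

\begin{prop}\label{upper}
For admissible $r$, there is a Borel set $G\subset G_0$ with $\Vol(M\setminus G)\leq C_R\delta r^{-n-1}$ such that, for all $x,x'\in G$ with $d(x,x')\leq R$,
$$d_Y(\psi x,\psi x')\leq d(x,x')+C_Rr^2.$$
\end{prop}

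\begin{proof}
Let $\sigma=\sigma_{G_0}$, and let $u$ be as in \eqref{u}. The function
$$\mathcal I\sigma(x)=\int_{\overline B(x,R)}d(x,z)^{1-n}d\sigma(z)$$
has integral at most $C\delta$ over $M$. Remove from $G_0$ the points where $\mathcal I\sigma>r^{n+1}$ or $\mathcal Nu>C_1r^2$. By Lemma \ref{nikodym} and $\delta\leq r^{n+3}$, the volume removed is at most
$$C\delta r^{-n-1}+C\delta^2r^{-2n-4}\leq C\delta r^{-n-1}.$$
By \eqref{kernel} and Lemma \ref{pencil} (2), the pencil between two remaining points satisfies
\begin{equation}\label{errors}
\int\kappa\,u+\int\kappa\,d\sigma\leq Cr^2.
\end{equation}

Let $\{y_j\}$ be a countable dense subset of $Y$. Apply Lemma \ref{push} to $G_0$ and $\varphi_j=\min\{d_Y(y_j,\cdot),R+1\}$, obtaining $U_j$ and $\zeta_j$. Remove a further invariant null set, so that every remaining point $x$ is a Lebesgue point of every $U_j$, with value $\varphi_j(\psi x)$. This defines $G$.

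By Lemma \ref{defect}, $|\zeta_j|\leq1+Cu$. So Lemma \ref{pencil} and \eqref{errors} give
$$|\varphi_j(\psi x')-\varphi_j(\psi x)|\leq\mathbb E[|\dot\omega_a|]+Cr^2\leq d(x,x')+Cr^2.$$
The right side is less than $R+1$ if $r_R$ is small. We conclude by letting $y_j$ tend to $\psi x$.
\end{proof}

\subsection{Lower bounds for distances}
The next proposition says that $b_\gamma$ decreases at almost unit speed from $\psi x$ to $\psi x'$, on average over the pairs $(\gamma,\theta)$ for which $\theta$ lies behind $x'$.

\begin{prop}\label{calib}
The set $G$ in Proposition \ref{upper} can be chosen with two more properties.
\begin{enumerate}
\item For all $x,x'\in G$, we have $m(\psi x)\leq A_0\,m(\psi x')$, where $A_0=e^{h_0(D+1)}$.
\item Let $x,x'\in G$ with $0<d(x,x')\leq R$, and let $v$ be the unit vector at $x$ pointing to $x'$. Then
$$\int_{\Gamma\times\cC(v,r)}\Big(d(x,x')-C_Rr^2-b_\gamma(\psi x)+b_\gamma(\psi x')\Big)_+d\mu_{\psi x}\leq C_Rr^{n+1}.$$
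\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: A coarse bound.} Apply Proposition \ref{upper} with radius $R'=2(D+R)$ and a small fixed value of $r$, which is admissible if $r_R$ is small enough. We get a set $G_1$, with $\Vol(M\setminus G_1)\leq C\delta$, such that
\begin{equation}\label{coarse}
d_Y(\psi x,\psi z)\leq d(x,z)+1\quad\text{for }x,z\in G_1\text{ with }d(x,z)\leq R'.
\end{equation}
Since $\log m$ is invariant and $h_0$-Lipschitz, (1) holds on $G_1$.

Let $\mathsf B=\overline B(o,D+R)$. By equivariance we may assume in (2) that $d(o,x)\leq D$. The pencil from $x$ to $x'$ then lies in $\mathsf B$. By \eqref{RN} and \eqref{coarse},
\begin{equation}\label{harnack}
\mu_{\psi x}\leq C\mu_{\psi z}\quad\text{for }x,z\in G_1\cap\mathsf B.
\end{equation}
Fix $y_*\in\psi(G_1\cap\mathsf B)$, and let $\varphi_\gamma$ be $b_\gamma-b_\gamma(y_*)$ truncated at $\pm(R'+2)$. By \eqref{coarse}, the truncation has no effect near $\psi(G_1\cap\mathsf B)$. Let $U_\gamma,\zeta_\gamma$ be given by Lemma \ref{push} for $\varphi_\gamma$ and $G_1$, and let $\sigma=\sigma_{G_1}$.

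\textbf{Step 2: The good set.} For $z\in G_1$, set
$$P(z,\gamma,\theta)=|\xi_\theta(z)-O\eta_\gamma(\psi z)|^2.$$
Define a $\Gamma$-invariant function on $X$ by
$$\Phi(x)=\int_{G_1}\int_{\Gamma\times\partial X}k_{z,\ell(z,\theta)}(x)\,P(z,\gamma,\theta)\,d\mu_{\psi z}\,dz.$$
Integrate first in $x$. By \eqref{kernel} and Lemma \ref{defect}, we get $\int_M\Phi\leq C\int_Mu^2\leq C\delta$.

Intersect $G_1$ with the set of Proposition \ref{upper} for $(R,r)$. Remove the points where $\Phi>r^{n+1}$ or $\mathcal I\sigma>r^{n+1}$. Remove also an invariant null set, so that the remaining points are Lebesgue points of all the $U_\gamma$ with the correct values. The resulting set $G$ has the required volume, and \eqref{errors} holds for the new measure $\sigma$.

\textbf{Step 3: Integration along the pencil.} Let $\theta\in\cC(v,r)$. At a point of $G_1\cap\mathsf B$, Lemma \ref{defect} and \eqref{elem} give
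$$-\zeta_\gamma(\dot\omega_a)\geq-\langle\dot\omega_a,O\eta_\gamma\rangle-Cu\geq|\dot\omega_a|-|\dot\omega_a+\xi_\theta|^2-P-Cu.$$
Outside $G_1$ we have $-\zeta_\gamma(\dot\omega_a)=0\geq|\dot\omega_a|-C$, and there $\sigma$ dominates the volume measure. Hence Lemma \ref{pencil} and \eqref{errors} yield
$$b_\gamma(\psi x)-b_\gamma(\psi x')\geq d(x,x')-Cr^2-C\int_{G_1}\kappa(z)P(z,\gamma,\theta)\,dz.$$
It remains to integrate the last term over $\Gamma\times\cC(v,r)$ against $\mu_{\psi x}$. By \eqref{harnack} and the second inequality of Lemma \ref{pencil} (2), the result is at most $C(\Phi(x)+\Phi(x'))\leq Cr^{n+1}$.
\end{proof}

To use this estimate, we need to know that caps are not too light.

\begin{prop}\label{near}
Let $G$ be as in Proposition \ref{calib}. For every $x\in G$ and every unit vector $v$ at $x$, we have $\mu_{\psi x}(\cC(v,r))\geq c_Rr^{n-1}$. Consequently, for all $x,x'\in G$ with $d(x,x')\leq R$,
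$$|d_Y(\psi x,\psi x')-d(x,x')|\leq C_Rr^2.$$
\end{prop}

\begin{proof}
Since $\Vol(M\setminus G)\leq Cr^2$, the set $G$ is $Cr^{2/n}$-dense in $X$. Let $j=\lceil\log(1/r)\rceil+j_0$, where $j_0$ is a large constant. Choose a maximal family of unit vectors $v_i$ at $x$, within angle $r/2$ of $v$, such that the points $\exp_x(jv_i)$ are at distance at least $10$ from each other. By (B), the directions $v'$ for which $\exp_x(jv')$ is within $10$ of a given point have visual measure at most $Ce^{-h_0j}$. So the family has at least $cr^{n-1}e^{h_0j}$ members.

For each $i$, approximate the points $\exp_x(tv_i)$, $t=1,\dots,j$, by points of $G$ within $Cr^{2/n}\leq\frac12$. Call the last one $z_i$. Proposition \ref{upper}, applied to consecutive points, gives
$$d_Y(\psi x,\psi z_i)\leq j(1+Cr^{2/n})\leq j+C.$$
By \eqref{RN}, \eqref{hemi} and Proposition \ref{calib} (1), it follows that $\mu_{\psi x}(\Sh(x,z_i))\geq ce^{-h_0j}$.

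If $\theta\in\Sh(x,z_i)$, then by (D) the point at time $j$ on $[x,\theta)$ is within $4$ of $\exp_x(jv_i)$. So these shadows are disjoint, and they lie in $\cC(v,r)$ if $j_0$ is large. Summing their masses proves the first claim.

Each $b_\gamma$ is $1$-Lipschitz on $Y$. Hence Proposition \ref{calib} (2) gives
$$cr^{n-1}\big(d(x,x')-Cr^2-d_Y(\psi x,\psi x')\big)_+\leq Cr^{n+1}.$$
This is the required lower bound. The upper bound is Proposition \ref{upper}.
\end{proof}

A short path in $N$ could still represent a very long element of $\Gamma$. We now exclude this.

\begin{prop}\label{far}
There is $R_1\geq D+2$, depending only on $(M,g_0)$, such that the following holds if $\delta_0$ is small. There is a Borel set $G_*\subset G_0$, with $\Vol(M\setminus G_*)\leq C\delta$, such that
$$d_Y(\psi x,\psi x')\geq D\quad\text{for all }x,x'\in G_*\text{ with }d(x,x')\geq R_1.$$
\end{prop}

\begin{proof}
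Fix $R_0$ with $e^{h_0(R_0-3-D)}\geq8nA_0^2$. Then fix $r_0\leq r_{R_0}$ such that
$$C_{R_0}r_0^2\leq1,\qquad C_{R_0}r_0^{n+1}\leq A_0e^{-h_0(R_0-3)}.$$
For small $\delta_0$ this value is admissible. Let $G_*$ be the set of Proposition \ref{calib} for $(R_0,r_0)$.

Let $x,x'\in G_*$ with $d(x,x')\geq R_1$. As $G_*$ is $C\delta^{1/n}$-dense, for small $\delta_0$ there is $x''\in G_*$ with $R_0-1\leq d(x,x'')\leq R_0$ and $\angle_x(x',x'')\leq r_0/2$. Let $\cC$ be the cap of radius $r_0$ about the direction from $x$ to $x''$. By (D), it contains $\Sh(x,x')$ if $R_1$ is large enough.

By \eqref{RN} applied to $\psi x$ and $\psi x''$, the set where $b_\gamma(\psi x)-b_\gamma(\psi x'')\geq R_0-3$ has $\mu_{\psi x}$-measure at most $A_0e^{-h_0(R_0-3)}$. On the rest of $\Gamma\times\cC$, the integrand in Proposition \ref{calib} (2) for the pair $x,x''$ is at least $1$. Thus $\mu_{\psi x}(\cC)\leq2A_0e^{-h_0(R_0-3)}$. Using \eqref{hemi} and \eqref{RN} once more,
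$$\frac1{4n}\leq\mu_{\psi x'}(\cC)\leq2A_0^2\,e^{h_0d_Y(\psi x,\psi x')}e^{-h_0(R_0-3)}.$$
The choice of $R_0$ now gives $d_Y(\psi x,\psi x')\geq D$.
\end{proof}

\subsection{From distance estimates to Gromov--Prokhorov stability}

\begin{proof}[Proof of Theorem \ref{precise}]
Part (1) is \eqref{TV}. For (2), let $r=\min\{\sqrt\eps,r_{R_1}\}$, which is admissible for $R_1$ if $\delta_0$ is small. Let $G$ be the intersection of $G_*$ with the set of Proposition \ref{near} for $(R_1,r)$. By \eqref{TV},
$$\Vol(N\setminus\psi(G))\leq C\delta\eps^{-(n+1)/2}.$$
Take two points of $G\subset M$, at distance $L\leq D$ in $M$. The distance in $N$ between their preimages is the minimum of $d_Y(\psi x,\psi x')$ over all their lifts $x,x'\in X$. Lifts with $d(x,x')=L$ show that this minimum is at most $L+C\eps$. For arbitrary lifts, Propositions \ref{near} and \ref{far} give
$$d_Y(\psi x,\psi x')\geq\min\{d(x,x')-C\eps,\ D\}\geq L-C\eps.$$
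We take for $S$ a compact subset of $\psi(G)$ of almost the same volume.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
Since $\dGP\leq1$, we may assume that $h(g)-h_0<\delta_0$. Take $\delta\in(h(g)-h_0,\delta_0]$ and apply Theorem \ref{precise} with $N=M$ and $\eps=\delta^{2/(n+3)}$. Then $\Vol(N\setminus S)\leq C\eps$. Extend the two distances to $N\sqcup M$ by
$$\hat d(y,x)=\min_{y'\in S}\big(\dist_g(y,y')+C\eps+\dist_{g_0}(F(y'),x)\big).$$
This is a metric by Theorem \ref{precise} (2), and $\hat d(y,F(y))=C\eps$ on $S$. For every Borel set $E\subset M$ we have $\Vol(E)\leq\Vol(S\cap F^{-1}(E))+C\eps$. So the Prokhorov distance between the normalized measures is at most $C\eps$. Finally, let $\delta$ decrease to $h(g)-h_0$.
\end{proof}

\subsection{Removing a subset with small boundary}

\begin{proof}[Proof of Corollary \ref{excision}]
Apply Theorem \ref{precise} with $\eps=r^2$. Then $\Vol(N\setminus S)\leq C\delta r^{-n-1}\leq Cr^n$. Hence $\Vol(M\setminus F(S))\leq Cr^n$, and $F(S)$ is $Cr$-dense.

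We claim that any $y,y'\in S$ are joined by a path of length at most $L+Cr$, where $L=\dist_{g_0}(F(y),F(y'))$, inside the $C_2r$-neighborhood of $S$, for some constant $C_2$. This is clear if $L<r$. Otherwise, divide a minimizing geodesic $\omega$ from $F(y)$ to $F(y')$ at times $t_j$, with steps between $r/2$ and $r$. For a parallel field $a$ along $\omega$ with $|a|\leq Ar$, set $x_j(a)=\exp_{\omega(t_j)}a(t_j)$. The balls $B(\omega(t_j),Ar)$ overlap at most $CA$ times. So the set of $a$ for which some $x_j(a)$ is outside $F(S)$ has measure at most $CAr^n$. For a large fixed $A$, this is less than the measure $cA^nr^n$ of all choices. Pick $a$ and $y_j\in S$ with $F(y_j)=x_j(a)$ for all $j$. Then
$$\dist_g(y_j,y_{j+1})\leq(1+Cr)(t_{j+1}-t_j)+Cr^2,$$
and the first and last $y_j$ are within $Cr$ of $y$ and $y'$. Joining consecutive points by minimizing geodesics proves the claim.

Choose a smooth function $\varphi$ on $N$ with $|\varphi-\dist_g(\cdot,S)|\leq r/4$ and $|d\varphi|\leq2$. By the coarea formula and Sard's theorem, there is a regular value $t\in[(C_2+1)r,(C_2+2)r]$ such that the domain $\Omega=\{\varphi\leq t\}$ has boundary area at most $2\Vol(N\setminus S)/r$. This domain contains the $C_2r$-neighborhood of $S$.

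Take a finite subset of $\Omega$ which is $r$-dense for the path metric of each component. Join each of its points to $S$ by an arc in $N$ of length at most $Cr$, in general position. Add to $\Omega$ thin tubes around these arcs, and smooth the corners. Since $n\geq3$, this adds as little boundary area as we wish. Let $Z$ be the complement of the resulting domain.

The bounds on $\Vol(Z)$ and $\Area(\partial Z)$ hold by construction. For the path metric of $N\setminus Z$, the set $S$ is $Cr$-dense. On $S$, this metric differs from $\dist_{g_0}(F(\cdot),F(\cdot))$ by at most $Cr$, by the claim and Theorem \ref{precise} (2). This gives the Gromov--Hausdorff bound. The Gromov--Prokhorov bound follows by the gluing used in the previous proof.
\end{proof}

\section{Optimality of the exponent}\label{s4}

\subsection{A thin shortcut}
Fix $\rho_0\in(0,\frac1{10}]$ such that the injectivity radius of $M$ is at least $100\rho_0$. Fix a point $p\in M$ and a unit vector $e$ at $p$. For a small parameter $\lambda>0$, set
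$$s=\rho_0\lambda^{n-3},\qquad\eps=\lambda^2s=\rho_0\lambda^{n-1},\qquad r=\sqrt\eps,\qquad\tau=\eps^{\frac{n+3}2}.$$
Note that $s\lambda\leq r\leq\lambda$. Let $I$ be the geodesic segment of length $s$ centered at $p$ and tangent to $e$. Let $g$ be a smooth metric conformal to $g_0$ such that
$$(1-\lambda^2)^2g_0\leq g\leq g_0,\qquad g=(1-\lambda^2)^2g_0\ \text{ on }I,$$
and $g=g_0$ outside the $\tau$-neighborhood of $I$. The $g$-length of $I$ is $s-\eps$. Let $d_g$ be the distance of the lift of $g$ to $X$. Constants below do not depend on $\lambda$.

Let $\phi_t$ be the geodesic flow of $g_0$. For $A\geq2$, let $\mathcal B_A\subset T^1M$ be the set of vectors based in $B(p,Ar)$ and within $A\lambda$ of $\pm e$. Let $\mathcal U_A=\bigcup_{|t|\leq A}\phi_t\mathcal B_A$. This set is covered by $C_A/r$ images of $\mathcal B_{A+1}$ under the flow. So its Liouville measure satisfies
\begin{equation}\label{liouville}
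|\mathcal U_A|\leq C_A\,r^{n-1}\lambda^{n-1}\leq C_A\,\eps^{\frac{n+1}2}.
\end{equation}
By (C), if we enlarge $\mathcal U_A$ by a distance $Cr$ and flow it for a bounded time, the result lies in $\mathcal U_{A'}$, for some $A'$ independent of $\lambda$.

\begin{lemme}\label{gain}
There is $A$ such that for all distinct $x,x'\in X$,
$$d_g(x,x')\geq d(x,x')-C\tau(1+d(x,x'))-2\eps\,\mathsf n(x,x').$$
Here $\mathsf n(x,x')$ is the number of lifts of $\mathcal B_A$ containing a vector tangent to the line through $x,x'$ and based within $\rho_0$ of the segment $[x,x']$.
\end{lemme}

\begin{proof}
Let $\omega$ be a $g$-minimizing path from $x$ to $x'$, parametrized by $g_0$-arclength. Call \emph{tubes} the lifts of the closed $\tau$-neighborhood of $I$. For each tube met by $\omega$, call \emph{passage} the arc between its first and last visits. A passage has $g$-length at most $2s$, hence $g_0$-length at most $4s$. So the passages are disjoint and at least $\rho_0$ apart, and on each of them the two lengths differ by at most $4\eps$. Thus any subarc of $\omega$ of length at most $2$ is longer than the $d$-distance between its ends by at most $C\eps$.

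\textbf{Step 1: $\omega$ stays within $Cr$ of $[x,x']$.} By Hessian comparison, the function $l=\sinh\dist(\cdot,[x,x'])$ satisfies $l''\geq l$ weakly along geodesics. Let $z$ maximize $l$ on $\omega$. Let $z_\pm$ be the points of $\omega$ one unit after and before $z$, or the endpoints of $\omega$ if these come first. Let $z'$ be the projection of $z$ to $[z_-,z_+]$, and $a_\pm=d(z',z_\pm)$.

We have $\cosh d(z,z_\pm)\geq\cosh d(z,z')\cosh a_\pm$ and $d(z,z_-)+d(z,z_+)\leq a_-+a_++C\eps$. Hence $d(z,z')\leq Cr$. Moreover,
$$l(z')\leq\frac{l(z_-)\sinh a_++l(z_+)\sinh a_-}{\sinh(a_-+a_+)}\leq\frac{l(z)}{\cosh(1/2)},$$
because for each sign either $l(z_\pm)=0$ or $a_\pm\geq\frac12$. Since $l(z)\leq e^{Cr}l(z')+Cr$, we get $l(z)\leq Cr$. In particular there are at most $C(1+d(x,x'))$ passages.

\textbf{Step 2: The gain on a passage.} Let $\theta$ be the endpoint of the ray from $x$ through $x'$, so that $d(x,x')=B_\theta(x)-B_\theta(x')$. Outside the passages, $B_\theta$ changes by at most the $g$-length. Consider a passage from $a$ to $b$, in the tube around a lift $I'$ of $I$. Its $g$-length is at least $(1-\lambda^2)d(a,b)$. So $|B_\theta(a)-B_\theta(b)|$ exceeds this length by at most $2\eps$. If $B_\theta$ is $(1-\lambda^2)$-Lipschitz along $I'$, then projecting $a$ and $b$ to $I'$ shows that the excess is at most $2\tau$.

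Otherwise, the angle between $\xi_\theta$ and $I'$ is at most $2\lambda$ at some point. By (A), the derivative of this angle along $I'$ is at most twice the angle. So the angle is at most $C\lambda$ on all of $I'$. By Step 1, some point of $[x,x']$ is within $Cr$ of $I'$, and there the tangent vector $-\xi_\theta$ is within $C\lambda$ of a tangent vector of $I'$. Follow both geodesics for a time at most $s/2$. By (C) and $s\lambda\leq r$, we reach the lift of $\mathcal B_A$ at the center of $I'$, for a suitable $A$. So this passage is counted in $\mathsf n(x,x')$. Summing over the passages proves the lemma.
\end{proof}

\subsection{The entropy of the shortcut}

\begin{lemme}\label{entropy}
We have $h(g)\leq h_0+C\eps^{(n+3)/2}$.
\end{lemme}

\begin{proof}
Fix $x\in X$, and let $v_\theta$ be the unit vector at $x$ pointing to $\theta$. The measure $\nu_x$ is $h_0$-Ahlfors regular for the visual metric $e^{-(\theta|\theta')_x}$ \cite{Bourdon}. So Christ's construction \cite[Theorem 11]{Christ} gives finite partitions $\mathcal Q_0,\mathcal Q_1,\dots$ of a subset of $\partial X$ of full measure, each refining the previous one, such that the cells of $\mathcal Q_j$ have diameter at most $Ce^{-j}$ and measure at least $ce^{-h_0j}$. If $\theta,\theta'$ lie in one cell of $\mathcal Q_j$, then $\phi_tv_\theta$ and $\phi_tv_{\theta'}$ are at distance at most $Ce^{t-j}$ for $0\leq t\leq j$.

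Let $T=\lceil\log(1/r)\rceil$. For an integer $k\geq0$, let $E_k$ be the union of the cells of $\mathcal Q_{k+T}$ containing some $\theta$ with $\phi_kv_\theta\in\mathcal U_A$. Then $\phi_kv_\theta\in\mathcal U_{A'}$ for all $\theta\in E_k$. We claim that
\begin{equation}\label{cond}
\nu_x(E_k\cap Q)\leq C\eps^{\frac{n+1}2}\nu_x(Q)\qquad\text{for }k\geq T\text{ and }Q\in\mathcal Q_{k-T}.
\end{equation}
Let $z$ be the point at time $k-T$ on a ray from $x$ to a point of $Q$. Consider the set
$$\mathcal V=\{-\xi_\theta(z');\ z'\in B(z,\rho_0),\ \theta\in E_k\cap Q\}.$$
It embeds in $T^1M$, and by (B) its Liouville measure is at least $ce^{h_0(k-T)}\nu_x(E_k\cap Q)$. The vector $-\xi_\theta(z')$ is asymptotic to $\phi_{k-T}v_\theta$ and at bounded distance from it. So its image by $\phi_T$ is within $Ce^{-T}\leq Cr$ of $\phi_{k+t}v_\theta$, for some $|t|\leq C$. Thus $\phi_T\mathcal V\subset\mathcal U_{A''}$ for some constant $A''$. Since the flow preserves the Liouville measure, \eqref{liouville} gives \eqref{cond}.

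By Lemma \ref{gain}, for almost every $\theta$ and all $t\geq0$,
$$d_g(x,\exp_x(tv_\theta))\geq t-C\tau(1+t)-C\eps\sum_{0\leq k\leq t}\mathbf 1_{E_k}(\theta).$$
The terms with $k<T$ contribute at most $C\eps T\leq1$. Split the other indices into their $2T$ residue classes modulo $2T$. The set $E_k$ is a union of cells of $\mathcal Q_{k+T}$, which is the partition used in \eqref{cond} for $E_{k+2T}$. So, conditioning successively, we get for each class $\mathcal K$ and each $b\in[0,1]$
$$\int\exp\Big(b\sum_{k\in\mathcal K,\ T\leq k\leq t}\mathbf 1_{E_k}\Big)d\nu_x\leq\big(1+Cb\,\eps^{\frac{n+1}2}\big)^{\frac t{2T}+1}.$$
Given a constant $C_3$, take $b=2TC_3\eps$, which is at most $1$ for small $\lambda$. H\"older's inequality over the $2T$ classes gives
$$\int\exp\Big(C_3\eps\sum_{0\leq k\leq t}\mathbf 1_{E_k}\Big)d\nu_x\leq C\exp\big(C\eps^{\frac{n+3}2}t\big).$$
The sphere of radius $t$ in $X$ has area at most $Ce^{h_0t}$. In polar coordinates, we conclude that $\int_Xe^{-h\,d_g(x,\cdot)}d\vol_g$ is finite for $h=h_0+C\eps^{(n+3)/2}$.
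\end{proof}

\subsection{The distance to the locally symmetric metric}
Let $\hat g$ be the constant multiple of $g$ with the volume of $g_0$. The scaling factor lies in $[1,1+C\tau]$, so $h(\hat g)\leq h(g)$.

\begin{lemme}\label{distance}
We have $\dGP((M,\hat g),(M,g_0))\geq c\eps$.
\end{lemme}

\begin{proof}
We show that every set of almost full measure contains a finite configuration whose distances cannot be approximated in $(M,g_0)$. Identify $B(p,10\rho_0)$ with a ball in $X$. For points of $\overline B(p,2\rho_0)$, the $g$-distances in $M$ and in $X$ agree.

\textbf{Step 1: Shortened pairs.} Let
$$\Omega=\{\exp_p(tv);\ \rho_0\leq t\leq2\rho_0,\ |v|=1,\ \angle(v,e)\leq c_1\lambda\}.$$
For $x\in\Omega$, let $x^*$ be its image under the geodesic symmetry at $p$. Along the half of $I$ in the direction $e$, the point $x$ is at distance at least $\rho_0/2$. So the angle between $I$ and the direction to $x$ stays below $Cc_1\lambda$ there. For a small fixed $c_1$, the distance from $x$ to the end of that half is therefore at most $t-\frac s2+\frac\eps4$. Passing through $I$, we obtain
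\begin{equation}\label{short}
d_g(x,x^*)\leq d(x,x^*)-\eps/2.
\end{equation}
Note that $\Vol(\Omega)\geq c\lambda^{n-1}\geq c\eps$.

\textbf{Step 2: Reference points.} In the model of $X$ by idempotent matrices \cite[\S19]{Mostow}, $\cosh^2d(z,z')$ is a bilinear function of the matrices representing $z$ and $z'$. So there are a real analytic map $\jmath:X\to\mathbb R^l$ with spanning image, and a nondegenerate symmetric bilinear form, such that $\cosh^2d(z,z')=\langle\jmath z,\jmath z'\rangle$. If $p_1,\dots,p_l\in X$ and the matrix $\mathsf G=(\cosh^2d(p_i,p_j))$ is invertible, then the $\jmath p_i$ form a basis, and
\begin{equation}\label{tri}
\cosh^2d(z,z')=\sum_{i,j}\cosh^2d(z,p_i)\,(\mathsf G^{-1})_{ij}\,\cosh^2d(p_j,z').
\end{equation}
By analyticity, the image under $\jmath$ of any nonempty open set spans $\mathbb R^l$. So we can fix small closed balls $\mathsf B_1,\dots,\mathsf B_l\subset B(p,\rho_0)$, independent of $\lambda$ and disjoint from the line containing $I$, such that $\mathsf G^{-1}$ is uniformly bounded for $p_i\in\mathsf B_i$.

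A line through a lift of $\mathcal B_A$ stays within $C\lambda$ of the corresponding axis for bounded time. Hence, for small $\lambda$, we have $\mathsf n(p_i,z)=0$ for $p_i\in\mathsf B_i$ and $z\in\overline B(p,2\rho_0)$. Lemma \ref{gain} gives
\begin{equation}\label{same}
|d_g(p_i,z)-d(p_i,z)|\leq C\tau.
\end{equation}

\textbf{Step 3: Conclusion.} Suppose that $\dGP<c_2\eps$. Taking nearest points in a common metric space, we get a set $S\subset M$ whose complement has normalized $\hat g$-volume at most $c_2\eps$, and a map $\iota:(S,\dist_{\hat g})\to(M,\dist_{g_0})$ which changes distances by at most $2c_2\eps$.

The symmetry at $p$ preserves the $g_0$-volume, which is comparable to the $\hat g$-volume. So if $c_2$ is small, $S$ contains points $p_i\in\mathsf B_i$ and a pair $x,x^*$ with $x\in\Omega$. Their images under $\iota$ are within $5\rho_0$ of each other, so they lift isometrically to $X$. By \eqref{same}, all the distances on the right side of \eqref{tri}, with $z=x$ and $z'=x^*$, change by at most $2c_2\eps+C\tau$ under $\iota$. Since $d(x,x^*)\geq2\rho_0$, it follows that
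$$|d(\iota x,\iota x^*)-d(x,x^*)|\leq C(c_2\eps+\tau).$$
On the other hand, \eqref{short} gives $d(\iota x,\iota x^*)\leq d(x,x^*)-\eps/2+2c_2\eps+C\tau$. These inequalities are incompatible when $c_2$ and $\lambda$ are small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
Given a small $\delta>0$, choose $\lambda$ so that $C\eps^{(n+3)/2}=\delta$, with $C$ as in Lemma \ref{entropy}. Then $h(\hat g)\leq h_0+\delta$, and Lemma \ref{distance} gives $\dGP((M,\hat g),(M,g_0))\geq c\,\delta^{2/(n+3)}$.
\end{proof}

\begin{thebibliography}{BBCG12}

\bibitem[BBCG12]{BBCG} L. Bessi\`eres, G. Besson, G. Courtois, S. Gallot, \emph{Differentiable rigidity under Ricci curvature lower bound}, Duke Math. J. 161 (2012), 29--67.

\bibitem[BCG95]{BCG95} G. Besson, G. Courtois, S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

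\bibitem[Bou95]{Bourdon} M. Bourdon, \emph{Structure conforme au bord et flot g\'eod\'esique d'un CAT$(-1)$-espace}, Enseign. Math. 41 (1995), 63--102.

\bibitem[CC96]{CC} J. Cheeger, T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996), 189--237.

\bibitem[Chr90]{Christ} M. Christ, \emph{A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral}, Colloq. Math. 60/61 (1990), 601--628.

\bibitem[C\'or77]{Cordoba} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. 99 (1977), 1--22.

\bibitem[GKL22]{GKL} C. Guillarmou, G. Knieper, T. Lefeuvre, \emph{Geodesic stretch, pressure metric and marked length spectrum rigidity}, Ergodic Theory Dynam. Systems 42 (2022), 974--1022.

\bibitem[Jan24]{Jang} H. C. Jang, \emph{Entropy stability for products of negatively curved symmetric spaces}, arXiv:2410.10982.

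\bibitem[KSX25]{KSX} D. Kazaras, A. Song, K. Xu, \emph{Scalar curvature and volume entropy of hyperbolic 3-manifolds}, J. Eur. Math. Soc. (2025), doi:10.4171/JEMS/1710.

\bibitem[MS97]{MS} W. P. Minicozzi II, C. D. Sogge, \emph{Negative results for Nikodym maximal functions and related oscillatory integrals in curved space}, Math. Res. Lett. 4 (1997), 221--237.

\bibitem[Mos73]{Mostow} G. D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Studies 78, Princeton University Press, 1973.

\bibitem[Rua22]{Ruan} Y. Ruan, \emph{The Cayley hyperbolic space and volume entropy rigidity}, arXiv:2203.14418.

\bibitem[Son23]{Song} A. Song, \emph{Entropy and stability of hyperbolic manifolds}, arXiv:2302.07422.

\bibitem[Sul79]{Sullivan} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979), 171--202.

\bibitem[Vil09]{Villani} C. Villani, \emph{Optimal transport: old and new}, Grundlehren der mathematischen Wissenschaften 338, Springer, 2009.

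\end{thebibliography}

\end{document}
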